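# Bidding Profiles for Online Scheduling: Related Machines and Restarts

Claude

*Autonomous unpublished manuscript*

## Abstract

Many online algorithms guess an unknown optimum by solving an instance of *online bidding*, a problem whose randomized robustness–consistency trade-off was recently determined through bidding profiles. It is usually unknown whether such a reduction loses anything. We show that it loses nothing for preemptive makespan minimization on related machines. The optimal competitive ratio of this problem is therefore exactly $e$, and its Pareto frontier with a predicted makespan is that of online bidding. For the non-preemptive problem, we raise the deterministic lower bound from $2.564$ to $e$, and the randomized lower bound from $2$ to $e$. We also give a deterministic $4.858$-competitive algorithm, improving the ratio $5.828$ that dates from 1997. Finally, we extend the approach to non-clairvoyant scheduling with restarts. There we determine the optimal randomized ratio, which is about $2.728$, and raise the deterministic lower bound from $3$ to $5$.

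## 1 Introduction

A learning-augmented algorithm receives a prediction along with its input. It should perform well when the prediction is correct (*consistency*) and keep a guarantee when it is not (*robustness*). One of the simplest problems of this kind is *online bidding*, in which a player pays for increasing bids until one of them reaches an unknown target. Without predictions, the optimal ratio is $4$ for deterministic and $e$ for randomized algorithms [CKNY08]. With a predicted target, Lee, Lee, Lee, Shin, and Yun [LLL+26] found the randomized Pareto frontier using *bidding profiles*. They asked which other problems this approach can address.

Online bidding matters largely because it models the doubling technique [CK06]. A textbook use of this technique is *makespan minimization on related machines*, where jobs arrive one by one and must be placed on machines of different speeds. Aspnes et al. [AAF+97] obtained the ratio $8$ by doubling. Berman, Charikar, and Karpinski [BCK00] improved it in 1997 to $3+\sqrt8\approx5.828$, and to $4.311$ with randomization. To our knowledge, these are the best upper bounds to date. The corresponding lower bounds are $2.564$ [ES15] and $2$ [EpS00].

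With preemption, Ebenlendr, Jawor, and Sgall [EJS09] gave an algorithm that is optimal for every vector of speeds. Its worst-case ratio, however, was only known to lie between $2.112$ [Ebe11] and the value $e$ given by randomized doubling [ES09]. Whether anything beats doubling has thus remained open.

### 1.1 Our contributions

We answer this question for the preemptive problem and improve both deterministic bounds for the non-preemptive one.

**Theorem 1.** *Consider online makespan minimization on arbitrarily many related machines.*

*(a) With preemption, the optimal competitive ratio is exactly $e$, for both deterministic and randomized algorithms.*

*(b) Without preemption, no algorithm, even a randomized one, has a competitive ratio below $e$.*

*(c) Without preemption, there is a deterministic polynomial-time $4.858$-competitive algorithm.*

The upper bound in (a) is due to [ES09, EJS09]; the lower bound is ours. It is a special case of a general equivalence: preemptive scheduling and randomized bidding admit the same guarantees as functions of the optimum, up to an arbitrarily small dilation. The frontier of [LLL+26] therefore carries over unchanged.

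**Theorem 2.** *For preemptive scheduling on related machines with a predicted optimal makespan, the randomized Pareto-optimal pairs include $(\rho(s),\chi(s))$ for every $s\in(0,1]$, where*
$$
\rho(s)=\frac{e^s}{s},\qquad 
\chi(s)=\begin{cases}(e^s-1)/s,& s\le \ln 2,\\ \xi(s)/s,& s\ge\ln 2,\end{cases}
$$
*and $\xi(s)\in[1,e]$ solves $\xi(2-\ln\xi)=e^s$.*

Our lower bounds turn a distribution over targets into classes of machines with widely separated speeds. Such machines behave like the hierarchical servers of Bar-Noy, Freund, and Naor [BFN01], for which the ratio $e$ is known to be tight in the fractional model. Our non-preemptive algorithm uses the *expected* cost of a randomized bidding strategy as a *deterministic* load threshold. The random shift of the profile appears only in its analysis.

We then turn to *scheduling with restarts*, in which every job poses its own bidding problem. Jäger, Sagnol, Schmidt genannt Waldschmidt, and Warode [JSSW23] gave strategies with ratios $6.197$ (deterministic) and $3.032$ (randomized). The known lower bounds were $3$ [JSSW23] and $2$ [MPT94].

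**Theorem 3.** *For minimizing total weighted completion time on one machine with restarts, the optimal randomized competitive ratio is*
$$
R:=\min_{g>1}\frac{(g-1)(2g-1)}{g\ln^2 g}\approx 2.728 .
$$
*No deterministic strategy has a ratio below $5$. Both lower bounds hold for unit weights.*

The table below lists the resulting ranges for the optimal ratios. Two of them are closed, and three still contain a gap.

| Problem | Previously | Now |
|---|---|---|
| Related machines, preemptive | $[2.112,\ e]$ | $e$ |
| Related machines, non-preemptive, deterministic | $[2.564,\ 5.828]$ | $[e,\ 4.858]$ |
| Related machines, non-preemptive, randomized | $[2,\ 4.311]$ | $[e,\ 4.311]$ |
| Restarts, randomized | $[2,\ 3.032]$ | $R\approx2.728$ |
| Restarts, deterministic | $[3,\ 6.197]$ | $[5,\ 6.197]$ |

Appendix A discusses further related work and the origins of our techniques.

## 2 Preliminaries

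**Notation.** We write $[n]=\{1,\dots,n\}$. For a set $J$ of jobs, $p(J)$ is their total size. The norm $\|\cdot\|$ is that of $L^2(0,\infty)$.

**Problem definitions.** In *scheduling on related machines*, the speeds $v_1\ge\dots\ge v_m>0$ are known. Jobs of sizes $p_1,p_2,\ldots>0$ arrive one by one, and the sequence may stop at any point. Job $j$ takes time $p_j/v_i$ on machine $i$.

A *non-preemptive* algorithm irrevocably assigns each arriving job to one machine. The *load* of a machine is the total time its jobs take. A *preemptive* algorithm irrevocably reserves time slots for the arriving job, possibly on several machines. A job never runs on two machines at once, and a machine never runs two jobs at once. The objective is the makespan, and $\mathrm{OPT}$ denotes the offline optimum in the same model. Scheduling with restarts is defined in Section 4.

**Strategies and profiles.** As in [LLL+26], a deterministic *bidding strategy* is a non-decreasing sequence $b=(b_k)_{k\in\mathbb Z}$ of positive numbers with limits $0$ and $\infty$. For a target $T>0$, let
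$$
k_b(T):=\min\{k:b_k\ge T\},\qquad \mathsf{cost}_b(T):=\sum_{k\le k_b(T)}b_k .
$$
We call $b_{k_b(T)}$ the *stopping bid*. A randomized strategy $B$ is a distribution over deterministic ones, and $\mathsf{cost}_B$ is its expected cost.

A *profile* $G$ drives the strategy $b_k=G(k+U)$, where $U$ is uniform on $(0,1]$. For the exponential profile $G(x)=\gamma^x$ with $\gamma>1$, the stopping bid is $T\gamma^V$ with $V$ uniform on $[0,1)$. Moreover,
$$
\mathbb E\sum_{k:\,b_k<T}b_k=\frac{T}{\ln\gamma},\qquad \mathsf{cost}_B(T)=\frac{\gamma T}{\ln\gamma}. \tag{1}
$$

**Performance measures.** Let $f:(0,\infty)\to(0,\infty)$ be non-decreasing. A bidding strategy *attains* $f$ if $\mathsf{cost}_B\le f$. A scheduling algorithm *attains* $f$ if, for all speeds and all $T$, its expected makespan is at most $f(T)$ on every sequence with $\mathrm{OPT}\le T$. Adversaries are oblivious.

An algorithm is *$\rho$-robust*, or $\rho$-competitive, if it attains $T\mapsto\rho T$. We scale the prediction to $1$. An algorithm is *$\chi$-consistent* if its expected cost is at most $\chi$ whenever the target, or $\mathrm{OPT}$, equals $1$. A pair $(\rho,\chi)$ is *Pareto-optimal* if it is achievable and no $(\rho',\chi)$ with $\rho'<\rho$ is.

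We use two known results.

**Fact 4** ([LLL+26, Theorem 1])**.** *For every $s\in(0,1]$, the pair $(\rho(s),\chi(s))$ is Pareto-optimal for randomized bidding strategies.*

**Fact 5** ([ES09])**.** *Given the speeds and a number $T$, a deterministic online algorithm can preemptively schedule within $[0,T]$ every job sequence whose optimal preemptive makespan is at most $T$.*

## 3 Optimal trade-off for related machines

Section 3.1 turns bidding strategies into schedules, and Section 3.2 proves the converse. We combine the two directions in Section 3.3.

### 3.1 Profile-driven schedules

For preemptive schedules, the doubling argument of [ES09] works with any strategy.

**Lemma 6.** *If a randomized bidding strategy attains $f$, then so does a randomized preemptive algorithm.*

*Proof.* Sample $b$, and give phase $k$ the time interval of length $b_k$ that starts at $\sum_{l<k}b_l$. Put job $j$ in phase $k_b(\mathrm{OPT}_j)$, where $\mathrm{OPT}_j$ is the optimum of the first $j$ jobs. The jobs of phase $k$ have optimum at most $b_k$, so Fact 5 schedules them within their interval. The makespan is at most $\mathsf{cost}_b(\mathrm{OPT})$. ∎

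Without preemption, we first need an efficiently computable lower bound on the optimum. Let $V_i:=v_1+\dots+v_i$, and let $a_1\ge\dots\ge a_j$ be the sizes of the first $j$ jobs in sorted order. Define
$$
\Lambda_j:=\max_{k\in[j]}\ \min_{i\in[m]}\ \max\Big\{\frac{a_k}{v_i},\ \frac{a_1+\dots+a_k}{V_i}\Big\}.
$$

**Lemma 7.** *The sequence $\Lambda_j$ is non-decreasing and at most the non-preemptive optimum. For every non-empty $J\subseteq[j]$, there are a machine $i$ and a job $j'\in J$ with $p(J)\le\Lambda_jV_i$ and $p_{j'}/v_i\le\Lambda_j$.*

*Proof.* A new job decreases no $a_k$, which gives monotonicity. Fix $k$, and let $i$ be the largest index of a machine that receives one of the $k$ largest jobs in an optimal schedule. Then $a_k/v_i\le\mathrm{OPT}$ and $a_1+\dots+a_k\le V_i\cdot\mathrm{OPT}$, so $\Lambda_j\le \mathrm{OPT}$.

For the last claim, let $j'$ be the job of $J$ that comes last in the sorted order, say at position $k$. Then $p(J)\le a_1+\dots+a_k$. Take the machine $i$ that attains the minimum for this $k$. ∎

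**Theorem 8.** *Let $B$ be a randomized bidding strategy that attains $f$. Let $u$ be a non-decreasing function such that, almost surely, the stopping bid for every $T$ is at most $u(T)$. Then a deterministic non-preemptive algorithm attains $f+u$.*

*Proof.* When job $j$ arrives, call machine $i$

- *eligible* for $j$ if $p_j/v_i\le u(\Lambda_j)$, and
- *open* if its current load is less than $f(\Lambda_j)$.

The algorithm assigns $j$ to the open eligible machine with the largest index. The new load of that machine is at most $f(\Lambda_j)+u(\Lambda_j)\le f(\mathrm{OPT})+u(\mathrm{OPT})$. It remains to show that such a machine always exists.

Suppose that job $n$ is the first one for which it does not. We construct a set of jobs and bound its total size in two incompatible ways.

*Construction.* Let $J_0:=\{n\}$. For $l=1,\dots,m$, let $t_l$ be the last job in $J_{l-1}$ for which machine $l$ is eligible, and put
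$$
J_l:=J_{l-1}\cup\{j<t_l: j\text{ is assigned to machine } l\}.
$$
If there is no such job, set $t_l:=0$ and $J_l:=J_{l-1}$. Let $J:=J_m$ and $I:=\{l:t_l>0\}$.

*Lower bound.* For $l\in I$, job $t_l$ either equals $n$ or is assigned to a machine of index less than $l$. Hence machine $l$ was not open when $t_l$ arrived, and the jobs added in step $l$ have total size at least $v_lf(\Lambda_{t_l})$. Therefore
$$
p(J)\ \ge\ p_n+\sum_{l\in I}v_l\,f(\Lambda_{t_l}). \tag{2}
$$

*Claim: if machine $l$ is eligible for a job $j\in J$, then $j\le t_l$.* We use induction on the step in which $j$ was added. If $j\in J_{l-1}$, the claim holds by the definition of $t_l$. Otherwise $j$ was added in a step $l'\ge l$, so $j<t_{l'}$. Job $t_{l'}$ was added before step $l'$. Machine $l'$ is eligible for it, and hence so is machine $l$, which is at least as fast. By induction, $t_{l'}\le t_l$, and the claim follows.

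*Upper bound.* Fix a realization $b$ of $B$, and let $J^k:=\{j\in J:k_b(\Lambda_j)=k\}$. Suppose that $J^k$ is non-empty. We apply Lemma 7 with $j=\max J^k$, for which $\Lambda_j\le b_k$. This gives a machine $i$ and a job $j'\in J^k$ such that
$$
p(J^k)\le b_k(v_1+\dots+v_i)\qquad\text{and}\qquad p_{j'}/v_i\le b_k\le u(\Lambda_{j'}).
$$
The last inequality holds because $b_k$ is the stopping bid for the target $\Lambda_{j'}$.

Every machine $l\le i$ is thus eligible for $j'$. By the claim, $j'\le t_l$, so $l\in I$ and $k\le k_b(\Lambda_{t_l})$. Summing over $k$ gives
$$
p(J)\ \le\ \sum_{l\in I}v_l\sum_{k\le k_b(\Lambda_{t_l})}b_k\ =\ \sum_{l\in I}v_l\,\mathsf{cost}_b(\Lambda_{t_l}).
$$
Neither $J$ nor the indices $t_l$ depend on $b$. Taking expectations yields $p(J)\le\sum_{l\in I}v_lf(\Lambda_{t_l})$, which contradicts (2). ∎

### 3.2 Generality of bidding strategies

The next lemma is the source of all our lower bounds for related machines.

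**Lemma 9.** *Let $0<T_1<\dots<T_N$, let $\pi$ be a probability vector with positive entries, and put $\bar\pi_i:=\pi_i+\dots+\pi_N$. Suppose that $y_1,\dots,y_N\ge0$ satisfy*
$$
y_i+\dots+y_j\ \le\ T_j\,\bar\pi_i\qquad\text{for all } i\le j. \tag{3}
$$
*If a randomized algorithm, preemptive or not, attains $f$, then $\sum_k y_k\le\sum_i\pi_if(T_i)$.*

*Proof.* Let $Y:=\sum_ky_k$. Fix $\varepsilon\in(0,1)$ and a large integer $M\ge2$, and put $n_i:=M^{2(N-i)}$. The instance is as follows.

- *Class* $i$ consists of $n_i$ machines of speed $\pi_i/n_i$, so its total speed is $\pi_i$.
- *Batch* $k$ consists of $Mn_k$ equal jobs of total size $(1-\varepsilon)y_k$. It is empty if $y_k=0$.

The batches arrive in the order $1,\dots,N$. A job of batch $k$ is tiny for the classes $i\ge k$, while batch $k$ has too few jobs to make much use of the classes $i<k$.

*The optimum after batch $j$ is at most $T_j$.* Give class $i$ the capacity $T_j\pi_i$. For $k=j,j-1,\dots,1$ in turn, distribute the amount $y_k$ among the classes $i\ge k$. These classes have total capacity $T_j\bar\pi_k$, of which $y_{k+1}+\dots+y_j$ is already used. So (3) guarantees enough room.

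Scale these amounts by $1-\varepsilon$ and spread them evenly over the machines of each class. On each machine, round the number of jobs from each batch up to an integer, and then discard surplus jobs. For $k\le i$, one job of batch $k$ takes time at most
$$
\frac{y_k}{Mn_k}\cdot\frac{n_i}{\pi_i}\le\frac{y_k}{M\pi_i}
$$
on a machine of class $i$. We obtain a non-preemptive schedule with makespan at most $(1-\varepsilon)T_j+Y/(M\min_i\pi_i)$. For large $M$, this is at most $T_j$.

*The online algorithm.* Let $C_j$ be its makespan after batch $j$. The sequence could end there, so $\mathbb E\,C_j\le f(T_j)$. Consider the work done by class $i$.

The jobs of batches $1,\dots,i$ run within $[0,C_i]$, so class $i$ does at most $\pi_iC_i$ work on them.

The later batches contain at most $M\sum_{k>i}n_k\le2n_i/M$ jobs. Each of them runs for at most $C_N$ time units, on one machine at a time. It therefore receives at most $C_N\pi_i/n_i$ work from class $i$.

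Summing over all classes, we get
$$
(1-\varepsilon)Y\ \le\ \sum_i\pi_iC_i+\frac{2C_N}{M}.
$$
Take expectations, let $M\to\infty$, and then let $\varepsilon\to0$. ∎

The constraints (3) are dual to bidding against the target distribution $\pi$. This gives a converse to Lemma 6.

**Theorem 10.** *Suppose that a randomized scheduling algorithm, preemptive or not, attains $f$, and that $f(T)\to0$ as $T\to0$. Then for every $q>1$, there is a randomized bidding strategy $B$ with $\mathsf{cost}_B(q^k)\le f(q^k)$ for all $k\in\mathbb Z$. In particular, $B$ attains $T\mapsto f(qT)$.*

*Proof.* We first consider finitely many targets $T_1<\dots<T_N$. Fix a positive probability vector $\pi$, and maximize $\sum_ky_k$ subject to (3) and $y\ge0$. The dual program asks for a cheapest fractional cover of $[N]$ by intervals, where $[i,j]$ costs $T_j\bar\pi_i$. Interval matrices are totally unimodular, so some optimal cover is integral. Deleting redundant intervals and moving left endpoints to the right does not increase the cost. We may thus assume that the cover is a partition.

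Consider the bidder who bids $T_j$ for each part $[i,j]$, in increasing order. This bid is paid exactly when the target is at least $T_i$. Hence the cost of the partition is the bidder's expected cost against $\pi$. By duality and Lemma 9, it is at most $\sum_i\pi_if(T_i)$.

By continuity, such a bidder also exists when $\pi$ has zero entries. The minimax theorem then gives a distribution over sets of bids whose expected cost is at most $f(T_i)$ for every $i$.

Apply this to the targets $q^k$ with $|k|\le N$. We obtain a distribution $\mu_N$ over sets $X\subseteq\mathbb Z$ of exponents. Since $\{0,1\}^{\mathbb Z}$ is compact, a subsequence of $(\mu_N)$ converges weakly to some $\mu$. The cost of $X$ for the target $q^k$ is
$$
\sum_{i<k}q^i\,\mathbf 1_{i\in X}\ +\ q^k+\sum_{i\ge k}(q^{i+1}-q^i)\,\mathbf 1_{X\cap[k,i]=\emptyset}.
$$
This is a sum of non-negative continuous functions of $X$, and so it is lower semicontinuous. Its expectation under $\mu$ is therefore at most $f(q^k)$.

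In particular, $X$ is almost surely unbounded above. For $k\le l$, the probability that $X$ has no element below $l$ is at most $f(q^k)/q^l$, which tends to $0$ as $k\to-\infty$. Hence $X$ is almost surely unbounded below as well, and $\mu$ defines a bidding strategy. The last statement follows by rounding $T$ up to a power of $q$. ∎

### 3.3 Competitive ratios and the Pareto frontier

*Proof of Theorem 1.* For the lower bounds in (a) and (b), fix $q>1$. We apply Lemma 9 with
$$
T_i=q^i,\qquad \bar\pi_i=q^{1-i},\qquad y_k=e\ln q .
$$
Constraint (3) reads $ez\le e^z$ with $z=(j-i+1)\ln q$, so it holds. We have $\pi_iT_i=q-1$ for $i<N$, and $\pi_NT_N=q$. Every $\rho$-competitive algorithm thus satisfies
$$
\rho\ \ge\ \frac{Ne\ln q}{(N-1)(q-1)+q}.
$$
Letting $N\to\infty$ and then $q\to1$ gives $\rho\ge e$.

For the upper bound in (a), Lemma 6 and (1) with $\gamma=e$ give a randomized $e$-competitive algorithm. A deterministic one is given in [EJS09].

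For (c), apply Theorem 8 to the exponential profile with $\gamma=1.858$. Since $\gamma/\ln\gamma<3$, we may take $f(T)=3T$ and $u(T)=1.858\,T$. The values $\Lambda_j$ are computable in polynomial time. ∎

The resulting algorithm is easy to state. It places job $j$ on the slowest machine whose load is below $3\Lambda_j$ and on which the job takes time at most $1.858\,\Lambda_j$.

*Proof of Theorem 2.* Fact 4 and Lemma 6 give a $\rho(s)$-robust, $\chi(s)$-consistent algorithm.

Suppose that some $\chi(s)$-consistent algorithm is $\rho'$-robust with $\rho'<\rho(s)$. Any sequence with $\mathrm{OPT}<1$ can be extended by one job so that $\mathrm{OPT}=1$, because the optimum depends continuously on the size of that job. The extension does not decrease the algorithm's makespan. Hence the algorithm attains
$$
f(T)=\begin{cases}\min\{\rho'T,\chi(s)\},&T\le1,\\ \rho'T,&T>1.\end{cases}
$$
Choose $q>1$ with $q\rho'<\rho(s)$. Theorem 10 gives a $\chi(s)$-consistent, $q\rho'$-robust bidding strategy, contradicting Fact 4. ∎

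## 4 Extension to scheduling with restarts

We now have one machine and $n$ jobs, all available at time $0$. Job $j$ has a known weight $w_j>0$ and an unknown size $p_j>0$. A *probe* of job $j$ with *timeout* $b$ takes time $\min\{p_j,b\}$. It completes the job if $p_j\le b$, and otherwise all its work is lost. The objective is $\sum_jw_jC_j$, where $C_j$ is the completion time of job $j$.

As in [JSSW23], a strategy may begin with infinitely many probes of finite total length. If a positive lower bound on the sizes is known, the probes with smaller timeouts can simply be skipped.

Put $x_j:=p_j/w_j$ and $S(x):=\sum_{j:x_j>x}w_j$. By Smith's rule [Smi56],
$$
\mathrm{OPT}=\frac12\sum_{i,j}w_iw_j\min\{x_i,x_j\}+\frac12\sum_jw_jp_j=\frac12\|S\|^2+\frac12\sum_jw_jp_j. \tag{4}
$$

### 4.1 Staggered profiles

The randomized strategy of [JSSW23] uses one shift for all jobs. We give each job its own shift.

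Let $g>1$ attain the minimum in the definition of $R$, and put $\gamma:=g^2$. Each job $j$ independently draws $U_j$ uniformly from $(0,1]$ and receives the *levels* $\gamma^{k+U_j}$ for $k\in\mathbb Z$. The strategy goes through the levels of all jobs in increasing order. At a level $\ell$ of an unfinished job $j$, it probes $j$ with timeout $w_j\ell$.

**Theorem 11.** *The staggered strategy is $R$-competitive.*

*Proof.* Job $j$ completes at the level $B_j=x_j\gamma^{V_j}$, where the $V_j$ are independent and uniform on $[0,1)$. By (1), the expected time spent on job $i$ at levels below $\ell$ is
$$
W_i(\ell)=w_i\Big(\frac{\min\{x_i,\ell\}}{\ln\gamma}+x_i\Pr[B_i<\ell]\Big).
$$
By independence, job $i\ne j$ delays job $j$ by $\mathbb E\,W_i(B_j)$ in expectation. The expected time spent on $j$ itself is $p_j(1/\ln\gamma+1)$, whereas $\mathbb E\,W_j(B_j)=p_j(1/\ln\gamma+1/2)$.

Let $W:=\sum_iW_i$ and $A(\ell):=\sum_jw_j\Pr[B_j>\ell]$. Then $\mathbb E\,C_j=\mathbb E\,W(B_j)+p_j/2$, and so
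$$
\mathbb E\sum_jw_jC_j=\int_0^\infty A(\ell)\,W'(\ell)\,d\ell+\frac12\sum_jw_jp_j. \tag{5}
$$

Both factors in the integral are non-negative combinations of dilations of $S$. For the first one,
$$
A(\ell)=\int_0^1S(\gamma^{-z}\ell)\,dz.
$$
For the second one, differentiation gives, almost everywhere,
$$
W'(\ell)\ln\gamma=\sum_{i:\,x_i>\ell/\gamma}w_i\min\Big\{\frac{x_i}{\ell},1\Big\}=\frac1\gamma S(\ell/\gamma)+\int_{1/\gamma}^1S(c\ell)\,dc .
$$
The function $\ell\mapsto S(c\ell)$ has norm $c^{-1/2}\|S\|$. Minkowski's inequality therefore yields
$$
\|A\|\le\frac{g-1}{\ln g}\,\|S\|,\qquad \|W'\|\le\frac{2-1/g}{2\ln g}\,\|S\|.
$$
By the Cauchy–Schwarz inequality, the integral in (5) is at most $\frac R2\|S\|^2$. Comparing with (4) and using $R\ge1$ completes the proof. ∎

### 4.2 Lower bounds

Fix $H>1$ and $n\ge\sqrt H$, and let all weights be $1$. Let $X_1,\dots,X_n$ be independent with $\Pr[X_j>y]=y^{-1/2}$ for $y\ge1$.

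All sizes in this section lie in $(1,H]$. We may therefore cap timeouts at $H$. We may also delete every probe whose timeout is at most $1$ or at most an earlier timeout of the same job. Each remaining probe takes at least one time unit, so a strategy with finite cost makes finitely many probes.

For the $r$-th probe, we use the following notation.

- $x_r$ is the previous timeout of the probed job, or $1$ if there is none.
- $b_r=g_r^2x_r\le H$ is the timeout, where $g_r>1$.
- $N_r$ is the number of unfinished jobs when the probe starts.

The total completion time equals $\sum_rN_r\cdot(\text{duration of probe }r)$.

**Lemma 12.** *Suppose that a probe of job $j$ with timeout $b$ completes it exactly when $\min\{X_j,H\}\le b$. Suppose also that probes are chosen using only the earlier outcomes and the values $\min\{X_j,H\}$ of completed jobs. If all jobs are completed after finitely many probes almost surely, then*
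$$
\mathbb E\sum_r(2g_r-1)\,x_rN_r\ \ge\ \frac R2\,n^2\ln H-5n^2 .
$$

*Proof.* Put $\tau_r:=(2g_r-1)x_r$, $\ \pi_r:=1-1/g_r$, and $\theta_r:=\tau_r/\pi_r\ge1$. Given the history before probe $r$, the probed job $j$ satisfies $\Pr[X_j>y]=\sqrt{x_r/y}$ for $y\ge x_r$. The probe thus completes the job with conditional probability at least $\pi_r$. In particular, $\mathbb E\sum_r\pi_r\le n$.

*Step 1: a quadratic lower bound.* The number $N_r$ counts the probes $r'\ge r$ that complete a job. Both $\tau_r$ and $\pi_{r'}$ are determined before probe $r'$ is executed. With $Q(\theta):=\sum_{r:\theta_r>\theta}\pi_r$, we get
$$
\mathbb E\sum_r\tau_rN_r\ \ge\ \mathbb E\sum_{r\le r'}\theta_r\pi_r\pi_{r'}\ \ge\ \frac12\,\mathbb E\sum_{r,r'}\pi_r\pi_{r'}\min\{\theta_r,\theta_{r'}\}=\frac12\,\mathbb E\int_0^\infty Q(\theta)^2\,d\theta .
$$
On $[1,RH]$, we use $Q^2/2\ge Qh-h^2/2$ with $h(\theta):=n\sqrt{R/\theta}$. This gives
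$$
\mathbb E\sum_r\tau_rN_r\ \ge\ 2n\sqrt R\ \mathbb E\sum_r\pi_r\Big(\sqrt{\min\{\theta_r,RH\}}-1\Big)-\frac R2\,n^2\ln(RH). \tag{6}
$$

*Step 2: a bound for each probe.* We claim that
$$
\pi_r\sqrt{\min\{\theta_r,RH\}}\ \ge\ \sqrt{Rx_r}\,\ln g_r. \tag{7}
$$
First, $\pi_r^2\theta_r=x_r(2g_r-1)(g_r-1)/g_r\ge Rx_r\ln^2g_r$ by the definition of $R$. Second, $\pi_r\sqrt H\ge\pi_r\sqrt{b_r}=(g_r-1)\sqrt{x_r}\ge\sqrt{x_r}\ln g_r$. These two bounds prove (7).

*Step 3: summing over the probes.* Fix a job $j$ and a value $y\in[1,H)$. At most one probe of $j$ satisfies $x_r\le y<b_r$, and such a probe exists whenever $X_j>y$. Conditioning on the history before that probe gives
$$
y^{-1/2}=\Pr[X_j>y]=\mathbb E\sum_{r\text{ probes }j}\mathbf 1_{x_r\le y<b_r}\sqrt{x_r/y}.
$$
Multiply by $y^{-1/2}$, integrate over $[1,H)$, and sum over $j$. The result is
$$
\mathbb E\sum_r\sqrt{x_r}\,\ln g_r=\frac n2\ln H. \tag{8}
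$$
By (7), (8), and $\mathbb E\sum_r\pi_r\le n$, the right-hand side of (6) is at least
$$
\frac R2n^2\ln H-\Big(2\sqrt R+\frac R2\ln R\Big)n^2 .
$$
The constant in parentheses is less than $5$. ∎

*Proof of Theorem 3.* The upper bound is Theorem 11.

*Randomized lower bound.* Let $p_j:=\min\{X_j,H\}$. We have $\mathbb E\,p_j\le2\sqrt H$, and $\mathbb E\min\{p_i,p_j\}=1+\ln H$ for $i\ne j$. Since $n\ge\sqrt H$, equation (4) gives
$$
\mathbb E\,\mathrm{OPT}\le\frac{n^2}{2}(\ln H+5).
$$
Fix the random bits of a strategy with a finite competitive ratio. Given the history, probe $r$ has expected duration
$$
x_r+\int_{x_r}^{b_r}\sqrt{x_r/y}\,dy=(2g_r-1)x_r .
$$
By Lemma 12, the expected cost is at least $\frac R2n^2\ln H-5n^2$. Letting $H\to\infty$ shows that the ratio is at least $R$.

*Deterministic lower bound.* Fix $\eta>0$ and a deterministic $\rho$-competitive strategy, and let $\mathrm{ALG}$ denote its cost. We answer its probes as in Lemma 12, but shorten the jobs as follows.

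- If $X_j>H$, set $p_j:=H$ and call $j$ *long*.
- Otherwise call $j$ *short*. When probe $r$ completes it, set $p_j:=\min\{X_j,(1+\eta)x_r\}$.

Almost surely $p_j>x_r$ for a short job, so this choice agrees with all earlier answers. Every outcome thus defines a fixed instance on which the strategy behaves as described. Hence $\mathrm{ALG}\le\rho\cdot\mathrm{OPT}$ almost surely.

Given the history, probe $r$ completes a short job with probability $\pi_r=1-1/g_r$, and it then lasts at least $x_r$. Otherwise it lasts $b_r$. Its expected duration is therefore at least $x_r(\pi_r+g_r)$. We bound this quantity in two ways.

First, $\pi_r+g_r\ge(2g_r-1)/2$. Lemma 12 then gives $\mathbb E\,\mathrm{ALG}\ge\frac R4n^2\ln H-\frac52n^2$.

Second, $(g_r-2)^2\ge0$ implies $g_r\ge4\pi_r$, so $\pi_r+g_r\ge5\pi_r$. Let $Y$ be the sum of $x_rN_r$ over the probes that complete short jobs. Then $\mathbb E\,\mathrm{ALG}\ge5\,\mathbb E\,Y$.

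To bound the optimum, run the short jobs in the order in which the strategy completed them, followed by the long jobs. If there are $Z$ long jobs, this shows
$$
\mathrm{OPT}\le(1+\eta)Y+Z\sum_j\min\{X_j,H\}.
$$
By the independence of the $X_j$, the last term has expectation at most $2n^2+n\sqrt H\le3n^2$. Consequently,
$$
\mathbb E\,\mathrm{ALG}\ \le\ \rho\,\mathbb E\,\mathrm{OPT}\ \le\ \frac{\rho(1+\eta)}{5}\,\mathbb E\,\mathrm{ALG}+3\rho n^2 .
$$
The quantity $\mathbb E\,\mathrm{ALG}/n^2$ is finite and tends to infinity with $H$. Hence $\rho(1+\eta)\ge5$, and letting $\eta\to0$ completes the proof. ∎

## 5 Conclusion

Preemptive scheduling on related machines is exactly as hard as randomized online bidding. This determines its competitive ratio and its robustness–consistency trade-off. Bidding profiles also yield a better deterministic algorithm without preemption, and an optimal randomized strategy for scheduling with restarts.

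The main remaining question is the non-preemptive ratio on related machines. Our analysis charges the full length of the last job on a machine, but takes no credit for the work done above the threshold. Using this work may lead to a better algorithm. It also remains open whether a deterministic strategy with restarts can achieve the ratio $5$.

## Appendix A: Further related work

**Online bidding.** Degryse et al. [DSDA26] obtained the randomized Pareto frontier independently of [LLL+26], for robustness at least $2.885$. Basiak et al. [BBST26] study exponential strategies under simultaneous bounds on the expected and the worst-case cost. Theorem 8 also involves two such quantities, namely the expected cost and the worst-case stopping bid.

**Related machines.** The rule of choosing the slowest feasible machine goes back to [AAF+97]. Carrying unused capacity across doubling phases is the idea behind [BCK00].

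The work closest to ours is [BFN01]. It studies identical servers where each job specifies a prefix of permitted servers. It proves that $e$ is optimal for fractional assignment, and obtains $e+1$ for integral assignment. Lemma 9 realizes this model through speeds and job sizes alone, and does so for arbitrary guarantees $f$. Its accounting of work is a form of the inequality of [EpS00]. Theorem 8 has the same shape as the bound $e+1$, a fractional load plus one job, but here the set of permitted machines grows with the optimum.

**Restarts.** Comparing the algorithm and the optimum as quadratic forms is the method of [JSSW23], who bound the eigenvalues of a Toeplitz matrix. Independent shifts lead to a smaller quadratic form, and Lemma 12 shows that no adaptive strategy improves on the resulting ratio. If interrupted jobs can be resumed rather than restarted, the optimal ratio is $2$ [MPT94].
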